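\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}

\title[Mean convex flow in pseudo-Euclidean spaces]{Mean convex flow in pseudo-Euclidean spaces: no null degeneration and a unique flow through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A spacelike submanifold moving by mean curvature can break down by becoming lightlike. When its normal bundle is indefinite, Huisken's monotonicity formula and the usual weak formulations of the flow are also lost. We treat closed acausal $n$-dimensional submanifolds of $\R^{n+1,k}$ with spacelike mean curvature vector, for all $n$ and $k$. We prove that null degeneration never occurs, and that the flow has a unique continuation through its singularities until it disappears. The whole flow sweeps out a uniformly spacelike $C^{1,\alpha}$ graph. Every blow-up limit is a convex Euclidean flow inside a spacelike $(n+1)$-plane, every singularity is a round sphere or cylinder, and the singular set has parabolic dimension at most $n-1$. Previously the singular behavior in dimensions $n\ge2$ was known for convex initial data.
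\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Notations}

Under the mean curvature flow (MCF), a closed convex hypersurface of Euclidean space shrinks to a round point \cite{Hui84,GH86}. A mean convex hypersurface can develop necks, but its flow is still well understood. Huisken and Sinestrari \cite{HS99} and White \cite{Whi00,Whi03} showed that its blow-up limits are convex, its singularities are cylindrical, and its singular set is small. Haslhofer and Kleiner \cite{HK17} rebuilt this theory on the noncollapsing estimate of Sheng--Wang \cite{SW09} and Andrews \cite{And12}.

In a pseudo-Euclidean space there is a second way for the flow to fail: the tangent planes may approach the light cone. This is called \emph{null degeneration}. When all normal directions are timelike, there are gradient estimates and a long-time existence theory \cite{LL21}. A closed submanifold, however, must have a spacelike normal direction. Andrews and Zhou \cite{AZ26} studied $M^n\subset\R^{n+1,k}$, where there is exactly one. They proved that spacelike-convex submanifolds shrink to round points, and that noncollapsing is preserved for acausal submanifolds with spacelike mean curvature. Hu and Ma \cite{HM26}, following Sun's Euclidean work \cite{Sun25}, proved that a spacelike curve with a one-to-one convex projection either shrinks to a round point or null-degenerates. They also showed that null degeneration does occur, even for a curve with spacelike curvature vector.

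In these results a flow that stays spacelike can only end in a round point. Two questions remain. (1) Can null degeneration be excluded for flows that form local singularities? (2) What do those singularities look like, and can the flow be continued past them? The Euclidean tools do not apply. The dissipation term in the monotonicity formula \cite{Hui90} has no sign, so neither the self-similarity of tangent flows nor the local regularity theorem is available.

We answer both questions for the full mean convex class of \cite{AZ26}. The main point is that the indefinite metric becomes invisible at small scales. Near a point of large curvature, the flow approaches a spacelike $(n+1)$-plane at a polynomial rate. The Lorentz boosts between successive scales are therefore summable.

\step{Basic notations.}
We write $\ip\cdot\cdot$ for the metric of $\R^{n+1,k}$, and $|v|=\sqrt{\ip vv}$ when $\ip vv\ge0$. In fixed orthonormal coordinates, $|\cdot|_E$ is the Euclidean norm, $\pi$ is the projection to $\R^{n+1}$, and $z\in\R^k$ denotes the timelike coordinates. The spacelike $(n+1)$-planes form a connected Riemannian symmetric space $\mathbb G$, with distance $\dist$. A subset of $\mathbb G$ is bounded exactly when its planes stay away from the light cone. For $P\in\mathbb G$, we let $z_P(w)$ be the $P^\perp$-component of $w$, and $|z_P(w)|$ its length for the metric $-\ip\cdot\cdot$.

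A spacelike submanifold is \emph{acausal} if $\ip{y-x}{y-x}>0$ for distinct points $x,y$ on it. Its position vector is $X$, its second fundamental form is $A$, and its mean curvature vector is $H$. It is \emph{mean convex} if $\ip HH>0$, and \emph{spacelike-convex} if $A(v,v)$ is spacelike for all $v\neq0$. The flow is $\partial_tX=H$. We put $\Box=\partial_t-\Delta$, and call $f$ \emph{caloric} if $\Box f=0$.

If $M_t^n$ is closed, connected and acausal, then $\pi$ embeds it as the boundary of a compact domain $K_t$. At a point $p=(x,t)$ of a mean convex flow we set
\[
P(p)=T_xM_t\oplus\R H\in\mathbb G .
\]

\step{Main results.}
Sections 2--5 treat the smooth flow.

\begin{theorem}\label{main1}
Let $M_0^n\subset\R^{n+1,k}$ be closed, connected, acausal and mean convex. Let $M_t$, $0\le t<T$, be its maximal smooth spacelike MCF. Then $T<\infty$ and $|H|$ is unbounded, but the planes $P(p)$ stay in a compact subset of $\mathbb G$. In particular, null degeneration does not occur. Moreover, there are $\alpha>0$ and $C$ such that, with $\nu=H/|H|$,
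\[
|A-\ip A\nu\nu|_E\le C|H|^{1-\alpha}.
\]
\end{theorem}

Sections 6--7 continue the flow past $T$. We describe it by its arrival time and by the graph it sweeps out.

\begin{definition}\label{def:cyl}
A \emph{cylindrical flow} from $M_0$ is a pair of continuous maps $\tau:K_0\to[0,\infty)$ and $Z:K_0\to\R^k$ with the following properties. The sets $M_t=\{(x,Z(x)):\tau(x)=t\}$ agree with the smooth flow for small $t$. Each of their points with $t>0$ is of one of two kinds:
\begin{itemize}
\item \emph{regular}: the sets $M_t$ form a smooth spacelike MCF in a backward parabolic neighborhood;
\item \emph{singular}: every sequence of parabolic blow-ups at the point subconverges smoothly, at negative times, to a shrinking cylinder $S^m(\sqrt{-2mt})\times\R^{n-m}$, $1\le m\le n$, in a spacelike $(n+1)$-plane.
\end{itemize}
\end{definition}

\begin{theorem}\label{main2}
Under the hypotheses of Theorem~\ref{main1}, there is exactly one cylindrical flow from $M_0$. It agrees with the smooth flow on $[0,T)$ and has the following properties.
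\begin{enumerate}
\item $\tau\in C^{1,1}(K_0)$, $Z\in C^{1,\alpha}(K_0)$ for some $\alpha>0$, and $\max\|DZ\|<1$.
\item The singular points form a compact set of parabolic Hausdorff dimension at most $n-1$. Elsewhere the flow is smooth and mean convex.
\item Every sequence of parabolic blow-ups, centered at points of the flow with times bounded away from $0$, subconverges smoothly at negative times. The limit is a convex ancient MCF of hypersurfaces in a spacelike $(n+1)$-plane.
\end{enumerate}
\end{theorem}

Section 8 gives examples. Acausality cannot be omitted, and the dimension bound is sharp.

\step{Methodology.}
We follow the order of \cite{HK17}: noncollapsing, a curvature estimate, a convexity estimate, and compactness. We use the noncollapsing theorem of \cite{AZ26}, and reprove it in the form we need. Since no bound for the tangent planes is known at this stage, these steps must be Lorentz invariant. We replace the local regularity theorem by an improvement of flatness in the manner of Savin \cite{Sav07}, whose oscillation estimate comes directly from noncollapsing. Compactness comes from the almost concavity of a Lorentzian distance function.

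A singular limit splits as a linear space times a closed convex flow. The convergence theorem of \cite{AZ26} then supplies one scale at which the flow is nearly Euclidean. From there we iterate, using that the timelike coordinates are caloric. This step is related to the codimension bounds of Colding and Minicozzi \cite{CM20}. The resulting estimate has the form of Naff's planarity estimate \cite{Naf22} for pinched Euclidean flows.

To pass through singularities we add a dimension and use graphs, an idea found in \cite{AG92,SS14}. Our approximating submanifolds are closed. They are modified far from the region of interest before any singularity can form.

\step{Table of notations.}
\begin{center}
\begin{tabular}{ll}
$\C$ & Closed cone of inward normal vectors (Section 2).\\
$D_t,\ d$ & Inner region and inner distance (Lemma~\ref{inner}).\\
$\varrho$ & Lorentzian parabolic distance \eqref{rho}.\\
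$x',\ W=(u,z)$ & Tangential and transverse coordinates (Sections 2--3).\\
$\E$ & Deviation from a spacelike $(n+1)$-plane (Section 5).\\
$\xi,\ e_0$ & Additional spacelike coordinate and its unit vector (Section 6).
\end{tabular}
\end{center}

\section{Avoidance and Barriers}

Let $M$ be closed, connected and acausal. The inner Euclidean unit normal $\nu_E\in\R^{n+1}$ of $K$ is normal to $M$. The normal spaces have signature $(1,k)$, and we set
\[
\C_x=\{\ell\in N_xM:\ \ip\ell\ell\ge0,\ \ip\ell{\nu_E}\ge0\}.
\]
Since $\mathbb G$ is connected, this cone does not depend on the coordinates. It is convex and self-dual, and $\ip V\ell\ge|V||\ell|$ on it. A normal vector orthogonal to a nonzero $\ell\in\C$ is not spacelike. Two nonzero elements of $\C$ are orthogonal only if they are null and proportional. If $M$ is mean convex then $H\in\C$, as one sees at a point maximizing $|\pi X|$.

\begin{lemma}\label{pair}
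Suppose two spacelike $n$-planes are orthogonal to a vector $\ell\ne0$ with $\ip\ell\ell\ge0$. Then they have orthonormal bases with $\ip{e_i}{f_j}=c_i\delta_{ij}$ and $c_i\ge1$.
\end{lemma}

\begin{proof}
Split a unit vector of the first plane into parts tangent and normal to the second. The normal part is orthogonal to $\ell$, so it is not spacelike. Hence the tangent part has length at least $1$. Now use the singular value decomposition.
\end{proof}

Let $x,y$ move by MCF, and let $w=y-x$. At a positive spatial local minimum of $\ip ww$, the vector $w$ is normal at both points. Taking second derivatives in the directions $(e_i,f_i)$ gives
\begin{equation}\label{avoid}
\partial_t\ip ww\ge-2\sum\ip{f_i-e_i}{f_i-e_i}=4\sum(c_i-1)\ge0 .
\end{equation}

Affine functions and the functions $\ip{X-a}{X-a}+2nt$ are caloric. Put $\mathcal AV=\sum\ip V{A_{ij}}A_{ij}$. The standard evolution equations hold in any signature \cite{AZ26}. They say that $H$, and $e^\perp$ for a constant vector $e$, are \emph{Jacobi fields}, meaning $(\nabla_t-\Delta)V=\mathcal AV$. They also give, in an orthonormal frame,
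\begin{equation}\label{evolA}
(\nabla_t-\Delta)A_{11}=\mathcal AA_{11}+2\sum\ip{A_{1j}}{A_{ij}}A_{1i}-2\sum\ip{A_{1i}}{A_{1j}}A_{ij}.
\end{equation}
A spacelike normal field satisfies $\ip{\nabla V}{\nabla V}\le|\nabla|V||^2$. So on a mean convex flow a spacelike Jacobi field satisfies
\begin{equation}\label{super}
\Box|V|\ge\frac{\ip HV^2}{n|V|}\ge\frac1n|H|^2|V| .
\end{equation}

Given $\ell\in\C$ at a point, we extend it to a \emph{test section} as follows. Solve $\nabla_t\ell=-\mathcal A\ell$ backward in time, and extend in space by radial parallel transport. Since $\ip{\mathcal A\ell}\ell\ge0$, the extension lies in $\C$ at earlier times. Write $h=\ip A\ell$. At the given point, the Codazzi equation shows that $\Box\ell=0$ as an ambient vector. Also $\Box\ip V\ell=0$ there for every Jacobi field $V$. In a frame that diagonalizes $h$ and is extended by parallel transport, \eqref{evolA} gives
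\begin{equation}\label{evolh}
\Box\ip{A_{11}}\ell=2\sum_{i>1}(h_1-h_i)\ip{A_{1i}}{A_{1i}}.
\end{equation}
Here $\ip{A_{1i}}{A_{1i}}\le0$ if $\ell\ne0$, because $A_{1i}\perp\ell$.

\begin{proposition}[cf.\ {\cite[Theorem 1.2]{AZ26}}]\label{preserve}
A smooth closed spacelike MCF preserves acausality and mean convexity. For such flows it also preserves the inequality
\begin{equation}\label{NC}
2|\ip{y-x}\ell|\le\Lambda\ip{H(x)}\ell\,|y-x|^2\qquad(x,y\in M_t,\ \ell\in\C_x).
\end{equation}
\end{proposition}

\begin{proof}
On a compact time interval, nearby points are spacelike separated. So \eqref{avoid} preserves acausality, and \eqref{super} preserves mean convexity.

The quotient $2\ip w\ell/(\ip H\ell|w|^2)$ extends continuously to the blown-up diagonal, where it equals $\ip{A(v,v)}\ell/\ip H\ell$. Let $\kappa$ be its maximum at some time. It suffices to show that the quotient, formed with a test section, has nonpositive time derivative at a maximum point. On the diagonal this follows from \eqref{evolh}.

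Off the diagonal, put $a=\kappa\ip H\ell$ and $\Phi=\frac a2|w|^2-\ip w\ell$. Then $\Phi$ has a zero spatial minimum, and $S=ag-h\ge0$ by the definition of $\kappa$. Let $R$ be the reflection in $w^\perp$, and let $w_i=\ip w{e_i}$. The first-order conditions say that $R\ell=\ell-aw$ is normal at $y$, and that $\nabla_ia=2S_{ij}w_j/|w|^2$. By Lemma~\ref{pair}, choose bases with $\ip{f_i}{Re_j}=c_i\delta_{ij}$. Taking second derivatives in the directions $(e_i,f_i)$, we get
\begin{align*}
\partial_t\Phi&\ge-\sum_i\Big(a\ip{f_i-e_i}{f_i-e_i}+2\nabla_ia\ip w{f_i-e_i}+2h_{ij}\ip{f_i-e_i}{e_j}\Big)\\
&=2\sum S_{ij}\Big((c_i-1)\delta_{ij}+\frac{2w_iw_j}{|w|^2}\Big)\ge0 .
\end{align*}
Thus the maximum does not increase. For the minimum all signs are reversed.
\end{proof}

A \emph{$\Lambda$-flow} is a smooth MCF of closed, connected, acausal, mean convex submanifolds that satisfies \eqref{NC}. The flow in Theorem~\ref{main1} is a $\Lambda$-flow for some $\Lambda$. The \emph{age} of a point is the time elapsed since the start of the flow. Until Section 6, constants depend only on $n,k,\Lambda$, unless they refer to a particular sequence or we say otherwise.

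Set $m(a,t)=\min_{y\in M_t}\ip{y-a}{y-a}$ and $D_t=\{a:\pi a\in K_t,\ m(a,t)>0\}$. On $D_t$ put $d=\sqrt m$. A minimizing $y$ is called a \emph{nearest point}.

\begin{lemma}\label{inner}
The following hold for a $\Lambda$-flow.
\begin{enumerate}
\item Let $q$ be nearest to $a\in D_t$, and let $\nu=(a-q)/d$. Then $\nu\in\C_q$ and $\ip H\nu\le n/d$. For almost every such $t$, we have $\partial_td=-\ip H\nu$.
\item If $\nu\in\C_x$ is a unit vector and $0<R\le(\Lambda\ip H\nu)^{-1}$, then $x+R\nu\in D_t$ and $d(x+R\nu,t)=R$.
\item For $t'<t$, we have $D_t\cup M_t\subset D_{t'}$. On $D_t\cup M_t$,
\[
0\le m(\cdot,t')-m(\cdot,t)\le2n(t-t').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $b_s=(1-s)b_0+sb_1$ we have
\begin{multline}\label{segment}
\ip{y-b_s}{y-b_s}=(1-s)\ip{y-b_0}{y-b_0}+s\ip{y-b_1}{y-b_1}\\-s(1-s)\ip{b_1-b_0}{b_1-b_0}.
\end{multline}
With $b_0=q$ and $b_1=a$ this gives $m(b_s,t)\ge s^2d^2$. So the projected segment stays in $K_t$, and $\nu\in\C_q$. The other claims in (1) follow from the second derivative test and from differentiating a minimum.

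In (2), \eqref{NC} gives $m(x+s\nu,t)=s^2$ for $s\le R$. So the projected segment, which starts inward, stays in $K_t$. For points of $D_t$, part (3) follows from (1). For points of $M_t$, let $R\to0$ in (2) and use $-\partial_td\ge\min|H|>0$.
\end{proof}

In particular, for any two points of the flow we may define
\begin{equation}\label{rho}
\varrho\big((x,t),(y,t')\big)^2=|y-x|^2+|t-t'| .
\end{equation}
We do not assume a triangle inequality for $\varrho$.

Given a point $p$ of the flow and a unit $\nu\in\C$ there, \emph{adapted coordinates} are orthonormal coordinates $(x',u,z)\in\R^n\times\R\times\R^k$ with $p=(0,0)$, tangent plane $\R^n$, and $\nu=\partial_u$. We write $W=(u,z)$, and $|W|$ for its Euclidean norm.

\begin{lemma}\label{height}
Let $\beta=\ip{H(p)}\nu$. In adapted coordinates, every point $q$ of the flow with time $t\ge-c\beta^{-2}$ satisfies $|W(q)|\le C\beta\varrho(p,q)^2$.
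\end{lemma}

\begin{proof}
For a unit vector $\omega\in\R^k$, the normal $\ell=\nu+\omega$ lies in $\C$ and has $\ip H\ell\le2\beta$. For $t\ge0$, apply the maximum principle to $\Lambda\beta(\ip XX+2nt)\pm\ip X\ell$.

For $t\le0$, Lemma~\ref{inner}(2),(3) give $2\ip y\ell\le\Lambda\ip H\ell|y|^2$ for $y\in M_t$ and all $\ell\in\C_p$. Hence
\begin{equation}\label{oneside}
2u\le\Lambda\beta|y|^2,\qquad u+|z|\le\Lambda\beta|y|^2 .
\end{equation}
Let $R=(2\Lambda\beta)^{-1}$, and let $b\in M_t$ be nearest to $R\nu$. Then $|b|^2-2Ru(b)\le2n|t|$. With \eqref{oneside} this gives $|b|^2\le4n|t|$ and $R|u(b)|\le n|t|$, and then $|b|_E\le C\sqrt{|t|}$.

Now apply \eqref{NC} at $b$ with $\ell=R\nu-b$, for which $\ip H\ell\le n$. We get
\[
R|u(y)|\le C\big(|y|^2+|t|+|\ip yb|\big)\le C\big(|y|^2+|t|+\sqrt{|t|}\,|z(y)|\big).
\]
By \eqref{oneside}, the last term can be absorbed when $\beta^2|t|\le c$.
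\end{proof}

\section{The curvature estimate}

Let $Q_r=\{|x'|\le r,\ |u|\le r,\ -r^2\le t\le0\}$. We call a $\Lambda$-flow \emph{$\epsilon$-flat} in $Q_1$ if two conditions hold there. Each coordinate of $W$ is at most $\epsilon$ in absolute value on the flow. The domain $K_t$ contains the part $u>\epsilon$ and misses the part $u<-\epsilon$.

\begin{proposition}\label{flat}
If a $\Lambda$-flow is $\epsilon$-flat in $Q_1$ and $\epsilon\le c$, then in $Q_{1/2}$ it is a graph $W(x',t)$. Its derivatives of order $l$ are bounded by $C_l\epsilon$.
\end{proposition}

\begin{proof}
On the flow, $|dx'|^2=g-du^2+|dz|^2$. So the eigenvalues of the matrix $\ip{\nabla x^i}{\nabla x^j}$ are within $|\nabla W|^2$ of $1$. Also $\Box|W|^2=-2|\nabla W|^2$. Thus, if $w$ is a coordinate of $\pm W$ and $\phi(x',t)$ satisfies $\phi_t\ge\Delta_{\R^n}\phi$, then
\begin{equation}\label{comparison}
\Box\big(w-\epsilon\phi+n\epsilon\|D^2\phi\|_\infty|W|^2\big)\le0 .
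\end{equation}

\smallskip\noindent\emph{1. A ball of small oscillation.}
At time $-1/2$, maximize
\[
\Phi=u-64\epsilon|x'|^2+(64+256n)\epsilon|W|^2
\]
over the flow in $Q_1$. The flow covers the $x'$-disc, so the maximum is attained at a point $q$ with $|x'(q)|\le1/4$. The ambient gradient $\ell=\partial_u+O(\epsilon)$ of $\Phi$ is normal at $q$.

Suppose a point $y$ of this slice projects to $\pi q+s\pi\ell$ with $s>0$. Acausality gives $|y-q|_E\le Cs$, and then $\Phi(y)>\Phi(q)$, which is impossible. So this ray runs inside $K_t$, and $\ell\in\C$.

The inequality $\Delta\Phi\le0$ gives $\ip H\ell+512n\epsilon|\nabla W|^2\le128n\epsilon$. Hence $|\nabla W|\le1/2$ and $\ip H\ell\le C\epsilon$ at $q$. By \eqref{NC},
\[
|W(y)-W(q)-L(x'(y)-x'(q))|\le C\epsilon|y-q|_E^2,
\]
where $L$ is the slope of the tangent plane at $q$. Flatness forces $|L|\le C\epsilon$. Therefore $W$ oscillates by at most $\epsilon/2$ over a ball of fixed radius about $x'(q)$.

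\smallskip\noindent\emph{2. Decay of oscillation.}
Each coordinate $w$ of $W$ satisfies, possibly after a change of sign, $w\le\epsilon/2$ over that ball. Let $\phi$ solve the heat equation on the unit disc for $t\ge-1/2$, with lateral values $1$. As initial value take $1$ minus a bump of height $1/2$ supported in the ball. By \eqref{comparison}, $w\le\epsilon\phi+C\epsilon^3\le(1-c)\epsilon$ for $|x'|\le1/2$ and $t\ge-1/4$.

This can be repeated in smaller boxes, with any center, for as long as the rescaled flatness remains small. So for any sequence of flows with $\epsilon_j\to0$, the possibly multivalued functions $W/\epsilon_j$ subconverge uniformly on $Q_{3/4}$ to a single-valued H\"older function.

\smallskip\noindent\emph{3. Improvement of flatness.}
By \eqref{comparison}, this limit is a viscosity solution of the heat equation. In boxes of size $2\theta$ it is therefore within $C\theta^2$ of an affine function of $x'$. Fix $\theta$ small. It follows that, for small $\epsilon$, the flow is $\epsilon/2$-flat at scale $\theta$ about each of its points in $Q_{2/3}$. This holds after a Lorentz transformation within $C\epsilon$ of the identity. No other points enter the new box, since $|z|\le|\pi X|$ in coordinates centered on the flow.

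Iteration shows that the flow is a single graph with $|DW|\le C\epsilon$. It solves $W_t=g^{ij}(DW)W_{ij}$, whose coefficients are close to $\delta^{ij}$. The $L^p$ and Schauder estimates give the remaining bounds.
\end{proof}

\begin{theorem}\label{curv}
There is $\rho>0$ with the following property. Let $p$ be a point of a $\Lambda$-flow of age at least $r^2$, and suppose $\ip{H(p)}\nu\le1/r$ for a unit $\nu\in\C$. In adapted coordinates, the part of the flow with $|x'|,|u|\le\rho r$ and $|t|\le\rho^2r^2$ is a graph with $|DW|\le1/2$ and $|D^lW|\le C_lr^{1-l}$. This part contains all points with $\varrho(p,\cdot)\le\rho r/2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{height}, the flow is $C\rho$-flat at scale $4\rho r$. The condition on $K_t$ holds at $t=0$, because the $u$-axis meets the slice in the box only at $p$. By continuity it holds at the other times. Apply Proposition~\ref{flat}. The last assertion also follows from Lemma~\ref{height}.
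\end{proof}

We record three consequences. First, \emph{a $\Lambda$-flow extends as long as $|H|$ is bounded}. Indeed, by Lemma~\ref{inner}(3), the graphs centered on one late time slice cover the rest of the flow.

Second, applying the theorem at $q$ gives
\begin{equation}\label{harnack}
|H(q)|\ge\frac{c}{|H(p)|^{-1}+\varrho(p,q)},
\end{equation}
provided the age of $q$ exceeds $C$ times the square of the denominator.

The third consequence lets us compare planes.

\begin{lemma}\label{frame}
Let $p=(x,t)$ satisfy $r|H(p)|\ge\kappa>0$ and have age at least $Cr^2$, where constants may depend on $\kappa$. Let $q_0$ be nearest to $x$ at time $t-r^2/8n$. Then $|x-q_0|\ge cr$, and Theorem~\ref{curv} applies at $q_0$ at scale $cr$, with $\nu$ parallel to $x-q_0$. There are points $q_1,\dots,q_n$ in the same slice such that $\varrho(p,q_i)\le r$ for $0\le i\le n$, and the Gram matrix of the vectors $(q_i-x)/r$ has eigenvalues in $[c,C]$.
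\end{lemma}

\begin{proof}
Lemma~\ref{inner} gives $d(x,\cdot)\le r/2$ on this time interval. With \eqref{harnack} it also gives $-\partial_td\ge c/r$. So $|x-q_0|\ge cr$ and $\ip H\nu\le C/r$. Choose $q_i$ on the graph at $q_0$, over small multiples of the coordinate vectors.
\end{proof}

We call these points a \emph{frame of size $r$} at $p$. The span $P'$ of the vectors $q_i-x$ is at bounded distance from $T_{q_0}M\oplus\R\nu$. By linear algebra, for every $P\in\mathbb G$,
\begin{equation}\label{gram}
\dist(P,P')\le Cr^{-1}\max_i|z_P(q_i-x)| .
\end{equation}

\section{Convexity and compactness}

\begin{lemma}\label{strong}
Consider a smooth mean convex flow with connected slices, not necessarily closed, on a time interval $(t_1,t_2]$.
\begin{enumerate}
\item Suppose $B=A+\epsilon Hg$ has $B(v,v)\in\C$ everywhere, and $B(v,v)$ is not spacelike for some unit $v$ at time $t_2$. Then at every point there is a unit $v$ with $B(v,\cdot)=0$.
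\item If a Jacobi field lies in $\C$ everywhere and is not spacelike somewhere at time $t_2$, then it vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu=\min_{v,\ell}\ip{B(v,v)}\ell/\ip H\ell\ge0$. Test sections give smooth upper barriers for $\mu$. By \eqref{evolh}, locally $\Box\mu\ge-C|\nabla\mu|$ in the viscosity sense. The strong maximum principle gives $\mu\equiv0$.

At any point choose a minimizing pair $(v,\ell)$, and now extend both by parallel transport in space and time. Then \eqref{evolA} gives
\[
0\ge\Box\ip{B(v,v)}\ell\ge\ip{B(v,v)}{\mathcal A\ell}.
\]
If $B(v,v)\ne0$, it equals $c\ell$ with $c>0$, and the right side is $c|h|^2>0$. So $B(v,v)=0$. Since $\ip B{\ell'}$ is semidefinite for every $\ell'\in\C$, we get $B(v,\cdot)=0$. The proof of (2) is the same.
\end{proof}

\begin{proposition}\label{convex}
For every $\eta>0$ there is $R$ such that $A(v,v)+\eta H\in\C$ for all unit $v$, at every point of a $\Lambda$-flow of age at least $R|H|^{-2}$.
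\end{proposition}

\begin{proof}
Let $\epsilon\le\Lambda$ be the infimum of the admissible $\eta$, and suppose $\epsilon>0$. Rescale nearly extremal examples so that $|H|=1$. Theorem~\ref{curv} gives a local mean convex limit flow to which Lemma~\ref{strong}(1) applies.

Work on an open set where $\ker B$ has constant rank $l\ge1$, and let $v$ be a unit section of $\ker B$. Since $A(v,\cdot)=-\epsilon\ip v\cdot H$, equation \eqref{evolA} gives $((\nabla_t-\Delta)B)(v,v)=0$. Differentiating $B(v,\cdot)=0$ then gives $\sum B(\nabla_iv,\nabla_iv)=0$. Hence $\ker B$ is parallel.

For unit $w\perp\ker B$, the sectional curvature of $v\wedge w$ therefore vanishes. By the Gauss equation it equals $-\epsilon\ip H{A(w,w)}$. Taking the trace of $\ip HA$, we obtain $|H|^2=-\epsilon l|H|^2$, a contradiction.
\end{proof}

We use the following result of Andrews and Zhou \cite[Theorem 1.3]{AZ26}. A closed embedded spacelike-convex $M^m\subset\R^{m+1,k}$, of turning number one if $m=1$, shrinks to a point and is asymptotic to a round shrinking sphere in a spacelike $(m+1)$-plane. The case $m=1$ is also proved in \cite{HM26}.

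\begin{theorem}\label{compact}
Let $p_j=(0,0)$ be points of $\Lambda$-flows with ages tending to infinity and $|H(p_j)|\ge1$. After applying linear isometries and passing to a subsequence, the following hold.
\begin{enumerate}
\item Points with $t\le0$ and bounded $\varrho(p_j,\cdot)$ remain in a bounded set. For $t<0$ the flows converge locally smoothly, with multiplicity one, to a mean convex flow $M_t$. Each $M_t$ is acausal, projects onto a connected convex hypersurface, and has $A(v,v)\in\C$.
\item If $|H(p_j)|\to\infty$, then $M_t=E\times M_t'$ for a spacelike subspace $E$ with $\dim E\le n-1$. For $t$ near $0$, the factor $M'_t\subset E^\perp$ is closed and spacelike-convex, and it shrinks to the origin. All limit points at time $0$ lie in $E$.
\end{enumerate}
\end{theorem}

\begin{proof}
Estimates below hold on each bounded range of times and distances once $j$ is large. The conditions on age are then satisfied.

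\step{Step 1: Concavity of the inner distance.}
Call a sequence $a_j\in D^j_t$ \emph{interior} at time $t$ if, for some $c>0$, we have $d(a_j,t)\ge c$ and
\begin{equation}\label{interior}
|H(q)|\ge c\,(1+|t'|+|q-a_j|^2)^{-1/2}\qquad(q\in M^j_{t'},\ t'\le t).
\end{equation}
Lemma~\ref{inner} and \eqref{harnack} give two examples. The first consists of points of the flow with $|H|\ge c$ and times in $[t+c,0]$. The second is $a_j=x_j+\epsilon\nu_j$, where $x_j\in M_t^j$ and $c\le|H|\le\ip H{\nu_j}\le(2\Lambda\epsilon)^{-1}$. In the second case \eqref{oneside} gives $|q-a_j|^2\ge\frac12|q-x_j|^2$.

Let $q$ be nearest to $a\in D_t$, and suppose $A+\eta Hg$ is $\C$-valued at $q$ with $n\eta\le1$. For a vector $v$, let $q(s)$ be the geodesic with initial velocity $v^\top$. The function $\phi(s)=|a+sv-q(s)|^2$ is an upper barrier for $m(a+sv,t)$, and
\[
\tfrac12\phi''(0)\le\ip{v^\perp}{v^\perp}+n\eta|v^\top|^2\le\frac{\ip v{a-q}^2}{d^2}+n\eta\ip vv .
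\]
So, in the barrier sense,
\begin{equation}\label{concave}
\partial_v^2d\le n\eta\ip vv/d .
\end{equation}

Now let $a_j,b_j$ be interior at time $t$, with $\ip{a_j-b_j}{a_j-b_j}\le C$. We claim that all points of the segments $[a_j,b_j]$ are interior. By \eqref{interior} and Lemma~\ref{inner}(1), $d(a_j,t')$ and $d(b_j,t')$ are as large as we wish at some fixed earlier time $t'$. By \eqref{segment}, the segment then lies in $D_{t'}$ with $d\ge c$.

Increase the time from $t'$ to $t$. While $d\ge c/2$ on the segment, \eqref{segment} transfers \eqref{interior} to its points. By Proposition~\ref{convex}, \eqref{concave} then holds with $\eta=o(1)$ wherever $d$ is bounded. This gives $d\ge c-o(1)$ on the segment. The claim follows by continuity.

Take $a_j=x_j+\epsilon\nu_j$ as above, and suppose $x_j,\nu_j,b_j$ are bounded. Then $d$ is bounded on the segment, so it is concave there up to $o(1)$. At $a_j$ it equals $\epsilon$, and its derivative is at most $\ip{\nu_j}\cdot$. Hence
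\begin{equation}\label{support}
\liminf\ip{b_j-x_j}{\nu_j}\ge0 .
\end{equation}

\step{Step 2: No escape along null directions.}
Fix $t<0$, and let $q_j\in M_t^j$ be nearest to $0$. Use coordinates centered at $0$ and parallel to the adapted coordinates at $q_j$ from Lemma~\ref{frame}. Near $q_j$ the flows subconverge to a smooth piece, which is mean convex by \eqref{harnack}.

Let $x_j,y_j$ be points of the flow with times in $[t/2,0]$. Suppose $|x_j|_E$ and $|y_j-x_j|$ are bounded. We claim that $|y_j|_E$ is bounded. Otherwise $(y_j-x_j)/|y_j-x_j|_E$ subconverges to a null vector $e$. Both sequences are interior at time $t$, and so are the points between them. Apply \eqref{support} to such points at arbitrarily large fixed Euclidean distance from $x_j$. This gives $e^\perp\in\C$ on the limit piece.

But $\ip{e^\perp}{e^\perp}=-|e^\top|^2$, so $e$ is normal to the piece. Then $\ip Xe$ is constant and $\ip He=0$. This is impossible, because $H$ is spacelike.

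By the claim and \eqref{gram}, the coordinates chosen for different values of $t$ differ by bounded transformations. We fix those for $t=-1$. The claim then holds on every bounded time interval, which proves the first assertion of (1).

\step{Step 3: Smooth convergence.}
Pass to a local Hausdorff limit. Call a limit point with $t<0$ \emph{good} if, along a subsequence, it is a limit of points whose unit tangent vectors and mean curvature vectors are bounded. Theorem~\ref{curv} applies near a good point $(x,t)$. By \eqref{support},
\begin{equation}\label{support2}
\ip{y-x}\ell\ge0\quad\text{for $\ell\in\C_x$ and all limit points $(y,t')$ with $t<t'\le0$.}
\end{equation}

Fix $t_0<0$. The origin and the limit of a small frame at $p_j$ span a spacelike $(n+1)$-simplex whose vertices have times greater than $t_0$. Let $a$ be its barycenter. Then $\ip{a-x}\ell\ge2c|\ell|_E$ at all good points with $t\le t_0$.

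Fix such a point $(x_0,t)$ and put $e=a-x_0$. At good points within distance $c$ of $x_0$, at times up to $t$, we have $\ip e\ell\ge c|\ell|_E$ on $\C$. So $f=|e^\perp|$ lies in $[c,|e|_E]$. Apply the same inequality to $\ell=e^\perp/f+\omega$, with $\omega\perp e^\perp$ a unit timelike normal. It shows that the normal space has a bounded orthonormal basis. Hence so does the tangent space.

By \eqref{super}, $\Box f\ge c'|H|_E^2$. At one of these points $p$, let $s$ be a small fixed multiple of $|H(p)|_E^{-1}$. By Theorem~\ref{curv}, $|H|_E\ge\frac12|H(p)|_E$ at earlier points with $\varrho(p,\cdot)\le s$. There $\Box\varrho^2=-(2n+1)$, so $f+c''\varrho^2/s^2$ is a supersolution. Hence $f\le f(p)-c''$ at some earlier point with $\varrho=s$.

If $|H(x_0,t)|_E$ were very large, we could repeat this more than $|e|_E/c''$ times within distance $c$ of $x_0$. That is impossible. So tangent planes and $|H|_E$ are bounded at good points, in terms of $t_0$ and $|x_0|_E$ only.

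Let $p$ be any limit point with $t<0$. By Lemma~\ref{frame} and Step 2, a bounded set contains good points $q$ with $\varrho(p,q)$ arbitrarily small. By the uniform bounds and Theorem~\ref{curv}, $p$ is good. This holds along every subsequence, so the convergence is smooth.

Inequality \eqref{NC} passes to the limit and gives acausality. By \eqref{support2}, $A(v,v)\in\C$, and $\pi M_t$ lies on one side of each of its tangent planes. It is not a union of hyperplanes, since $\ip H{\nu_E}>0$. So it is a connected convex hypersurface.

\step{Step 4: Splitting.}
Suppose $|H(p_j)|\to\infty$. By \eqref{harnack}, $|H|\ge c/\varrho$ on the limit, where $\varrho^2=|X|^2-t$. By Lemma~\ref{inner}(3) and Step 2, $\varrho$ takes arbitrarily small values. Let $E$ be the space of vectors that are everywhere tangent to the limit flow. It is spacelike, $\dim E<n$, and $M_t=E\times M'_t$.

Suppose $M'_t$ is noncompact at times arbitrarily near $0$. Let $e\in E^\perp$ be a limit of asymptotic directions at such times. By \eqref{support2}, $e^\perp\in\C$ for all $t<0$. Since $e\notin E$, Lemma~\ref{strong}(2) shows that $f=|e^\perp|>0$ for $t\ge t_1$, for some $t_1<0$.

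Compare $f$ with a small multiple of the caloric function $R^2-|X|^2-2n(t-t_1)$, for large $R$. The set where this function is positive is bounded, by Step 2. We get $f\ge c$ on some region $\{\varrho\le\varrho_0\}$. There \eqref{super} gives $\Box f\ge c\varrho^{-2}$, while $\Box(-\log\varrho^2)\le(2n+1)\varrho^{-2}$. So $f\ge c\log(\varrho_0/\varrho)$. This contradicts $f\le|e|_E$.

Thus $M'_t$ is closed for $t$ near $0$. Its projection has a strictly convex point, so $M_t'$ is spacelike-convex by Lemma~\ref{strong}(1). Its curvature is unbounded as $t\to0$, so it shrinks to a point $a$ at time $0$.

Choose coordinates with $E\subset\R^{n+1}$. By \eqref{support2}, a limit point $y$ at time $0$ has $\pi y\in E+\pi a$. Limit points are never timelike separated, so $y\in E+a$. Taking $y=0$ gives $a=0$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

For a point $p=(x,t)$ of a $\Lambda$-flow and $P\in\mathbb G$, define
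\[
\E(p,r,P)=r^{-1}\sup\big\{|z_P(y-x)|:\ y\in M_{t'},\ t'\le t,\ \varrho(p,(y,t'))\le r\big\}.
\]

\step{Step 1: Finding one nearly Euclidean scale.}

\begin{lemma}\label{start}
For every $\epsilon>0$ there is $\delta>0$ with the following property. If $r|H(p)|\ge1/\delta$ and $p$ has age at least $r^2/\delta$, then $\E(p,\theta r,P)\le\epsilon$ for some $\theta\in[\delta,1]$ and some $P$.
\end{lemma}

\begin{proof}
Take counterexamples with $\delta=1/j$ and $r=1$, and apply Theorem~\ref{compact}(2). By the theorem of Andrews and Zhou, there are $\theta<1$ and $P\supset E$ such that $z_P$ oscillates by at most $\epsilon\theta/2$ on $M'_{-\theta^2}$. The convex hull of this slice contains the later slices and the origin. So $|z_P|\le\epsilon\theta/2$ at all limit points with $-\theta^2\le t\le0$. By Theorem~\ref{compact}(1), $\E(p_j,\theta,P)\le\epsilon$ for large $j$, a contradiction.
\end{proof}

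\step{Step 2: Improving the approximation.}

\begin{lemma}\label{improve}
There is $\epsilon_0\in(0,\frac14)$ with the following property. Suppose $\E(p,r,P)\le\epsilon\le\epsilon_0$, $r|H(p)|\ge1/\epsilon_0$, and $p$ has age at least $r^2/\epsilon_0$. Then there are $\theta\in[\epsilon_0,\frac12]$ and $P'$ with
\[
\E(p,\theta r,P')\le\epsilon/2,\qquad\dist(P,P')\le\epsilon/\epsilon_0 .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\epsilon_0=1/j$, $r=1$, $p_j=(0,0)$ and $P=\R^{n+1}$. By \eqref{gram}, Theorem~\ref{compact} holds in these coordinates. Near time $0$ the limit $E\times M'_t$ lies in $\R^{n+1}$. By \cite{Hui84,GH86}, its blow-ups at the origin converge to a shrinking cylinder. The caloric functions $w_j=z/\epsilon_j$ are bounded by $1$ on $\{\varrho\le1\}$. They subconverge, at negative times, to a caloric function $w$ on the limit.

\smallskip\noindent\emph{1. Control up to time zero.}
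Let $v$ be caloric with $|v|\le K$ on $\{\varrho\le3s\}$, on a flow with $|z|\le s/10$ there. Let $0<\delta\le s^2$. Consider a point $y$ of the flow with $\varrho\le s$ and time at least $-\delta$. Use the barrier $2Ks^{-2}(|X-y|^2+2n(t+\delta))$ on $\{|X|\le2s,\ t\ge-\delta\}$. It gives
\begin{equation}\label{timezero}
|v(y)|\le\sup_{t=-\delta,\ |X|\le2s}|v|+4nK\delta/s^2 .
\end{equation}

\smallskip\noindent\emph{2. A Liouville property.}
A caloric function on the ancient shrinking cylinder $S^m\times\R^{n-m}$ that is bounded by $C(1+\varrho)^{3/2}$ is affine. To see this, expand it in spherical harmonics. A coefficient of degree $i$ equals $|t|^{i(i+m-1)/2m}$ times an ancient solution of the heat equation on $\R^{n-m}$. By the growth bound and interior estimates, that solution is affine if $i=0$, constant if $i=1$, and zero if $i\ge2$.

\smallskip\noindent\emph{3. Affine approximation of $w$.}
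Let $\omega(s)=\inf_L\sup_{\varrho\le s}|w-L|$, the infimum being over affine maps on $\R^{n+1}$. We claim that $\omega(s)/s^{3/2}$ is bounded as $s\to0$.

Otherwise choose $s_i\to0$ such that this ratio at $s_i$ is at least half its supremum on $[s_i,\frac12]$. Let $L_i$ be optimal at scale $s_i$. Rescale $(w-L_i)/\omega(s_i)$ parabolically by $s_i^{-1}$. Comparing the optimal affine maps at successive dyadic scales shows that the rescaled functions are bounded by $C(1+\varrho)^{3/2}$. By part 2 they subconverge to an affine map. By \eqref{timezero} the convergence is uniform on $\{\varrho\le1\}$. This contradicts the choice of $L_i$.

\smallskip\noindent\emph{4. Conclusion.}
Choose $\theta<1/4$ and $L$ with $|w-L|\le\theta/10$ on $\{\varrho\le3\theta\}$. By \eqref{timezero}, $|w_j-L|\le\theta/8$ on $\{\varrho\le\theta\}$ for large $j$. At $p_j$ this gives $|L(0)|\le\theta/8$. Let $P'_j$ be the graph of $\epsilon_j(L-L(0))$. Then $\E(p_j,\theta,P'_j)\le\epsilon_j/2$ and $\dist(P,P_j')\le C\epsilon_j$, a contradiction for large $j$.
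\end{proof}

\step{Step 3: Summing the boosts.}

A $\Lambda$-flow sweeps out the graph of a map $Z$, whose tangent planes are the planes $P(p)$. Let $\tau$ be the arrival time, as a function on the projected region.

\begin{proposition}\label{planar}
There is $\alpha=\alpha(n,k,\Lambda)\in(0,1)$ with the following property. Consider a $\Lambda$-flow with $|z|\le B$ and $|H|\ge1/B$, and let $t_0>0$. At every point $p$ of age at least $t_0$,
\begin{gather}
\dist(P(p),\R^{n+1})\le C,\qquad\E(p,r,P(p))\le Cr^\alpha\quad\text{for }r\ge|H(p)|^{-1},\label{decay}\\
|D^2Z|\le C|H|^{1-\alpha},\qquad|D\tau|\le C|H|^{-1},\qquad|D^2\tau|\le C.\label{second}
\end{gather}
On any segment in the projection of this part of the flow, $DZ$ has $\alpha$-H\"older seminorm at most $C$. Here $C$ depends also on $B$ and $t_0$.
\end{proposition}

\begin{proof}
Suppose first that $|H(p)|$ is bounded. Then $z$ is a bounded caloric function on a graph of definite size about $p$. Interior estimates bound $\nabla z$ and $\partial_tz/|H|$, so $P(p)$ is bounded. In this case \eqref{decay} and \eqref{second} follow from Theorem~\ref{curv}.

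Suppose now that $|H(p)|$ is large. Lemma~\ref{start} gives $r_0\in[c,\sqrt{\epsilon_0t_0}]$ and $P_0$ with $\E(p,r_0,P_0)\le\epsilon_0$. By \eqref{gram} and $|z|\le B$, the plane $P_0$ is bounded. Lemma~\ref{improve} gives $r_i$ and $P_i$ with
\[
\epsilon_0r_i\le r_{i+1}\le r_i/2,\qquad\E(p,r_i,P_i)\le2^{-i}\epsilon_0,\qquad\dist(P_i,P_{i+1})\le2^{-i}.
\]
We stop at the first $N$ with $r_N|H(p)|<1/\epsilon_0$. Then $r_N|H(p)|\ge1$. With $\alpha=\log2/\log(1/\epsilon_0)$ we have $2^{-i}\le(r_i/r_0)^\alpha$.

Apply interior estimates to $z_{P_N}$ on the graph about $p$ from Theorem~\ref{curv}. They give $\dist(P(p),P_N)\le C2^{-N}$. So $\dist(P(p),P_i)\le C2^{-i}$ for all $i$. This proves \eqref{decay}, the case $r\ge r_0$ being immediate from the bounds on $z$ and $P(p)$.

After rescaling to $|H(p)|=1$, the map $(x',t)\mapsto\pi X$ is a uniformly regular change of variables near $p$. This gives the bounds on $\tau$, and shows that $|H|^{-1}$ has bounded gradient. The bound on $D^2Z$ follows from \eqref{decay} and interior estimates for $z_{P(p)}$.

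Finally let $p,p'$ project to the ends of a short segment of length $s$. If $s|H|\le c$ at either end, integrate \eqref{second}. Otherwise \eqref{second} gives $|\tau(p)-\tau(p')|\le Cs^2$. Take a frame of size $s$ at the earlier point. By \eqref{decay} and \eqref{gram}, both $P(p)$ and $P(p')$ are within $Cs^\alpha$ of its span.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By \eqref{super}, $\Box|H|\ge|H|^3/n$. So $T<\infty$ and $|H|$ is bounded below. By the continuation criterion after Theorem~\ref{curv}, $|H|$ is unbounded. The maximum principle bounds $z$. Now apply Proposition~\ref{planar} with $t_0=T/2$. The tensor $A-\ip A\nu\nu$ is a restriction of the second fundamental form of the graph of $Z$, so it is bounded by \eqref{second}.
\end{proof}

\section{Proof of Theorem \ref{main2}, part i: Smooth approximation}

We work in $\R^{n+1,k}\times\R$, with an additional spacelike coordinate $\xi$ and $e_0=\partial_\xi$. The preceding sections apply with $n+1$ in place of $n$. Fix an open Euclidean ball $\mathcal B\supset M_0$ in $\R^{n+1,k}$.

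A \emph{capsule} with constant $\Lambda$ is a closed, connected, acausal, mean convex $N^{n+1}\subset\mathcal B\times\R$ with the following properties.
\begin{enumerate}
\item[(a)] It satisfies \eqref{NC}, and $|\ell|_E\le\Lambda\ip H\ell$ for all $\ell\in\C$.
\item[(b)] It is symmetric about a level of $\xi$, called the \emph{equator}. Above the equator, $-e_0^\perp$ is spacelike and lies in $\C$.
\end{enumerate}
If two points have heights that differ by more than a fixed constant, their difference satisfies $\ip ww\ge2|w|_E$. For such pairs the second inequality in (a) implies \eqref{NC}. So acausality and \eqref{NC} only need to be checked in slabs of fixed height.

A sequence of capsules with a common constant has \emph{waist} $M_s$ if, after moving the equators to $\xi=0$, it converges locally smoothly to $M_s\times\R$.

\step{Step 1: The initial capsules.}

By Proposition~\ref{filling}, $M_0$ bounds a smooth acausal graph $S$ with zero mean curvature. Let $\Delta_S\phi=-1$ with $\phi=0$ on $\partial S$. For a convex function $\psi$, consider
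\[
N=\{(x,\xi)\in S\times\R:\ \phi(x)=\psi(\xi)\}.
\]
Let $\nu'$ be the $TS$-component of the unit normal of $N$ in $S\times\R$. The mean curvature of $N$ within $S\times\R$ is
\[
\frac{1+\psi''|\nu'|^2+\nabla^2\phi(\nu',\nu')}{(|\nabla\phi|^2+\psi'^2)^{1/2}},
\]
and the remaining timelike part of $H$ is $-A_S(\nu',\nu')$.

Let $\psi_0$ vanish on $(-\infty,0]$, with $0\le\psi_0''\le\epsilon^{-2}$ and $\psi_0''=\epsilon^{-2}$ on $[\epsilon',\infty)$. Then $|\psi_0'|\le C/\epsilon$ on $N$. For small $\epsilon$, the formulas above show that $H$ is spacelike where $\xi\ge\epsilon'$. Where $\xi\le\epsilon'$, we have $H=H_{M_0}+\psi_0''|\nabla\phi|^{-1}w+o(1)$ as $\epsilon'\to0$. Here $w\in\C$ is the inner conormal of $S$. So $H$ is spacelike there too, once $\epsilon'$ is small.

Now take $\psi=\psi_0(|\xi|-2j)+\eta_j\xi^2$, with $\eta_j>0$ tending to zero rapidly. This gives capsules $N^j$ with a common constant. They approach $M_0\times\R$ uniformly on $|\xi|\le2j$.

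\step{Step 2: Capsules flow smoothly as long as their waist does.}

\begin{lemma}\label{capsule}
Let $N^j$ have waist $M_0$, and let $0<\delta<T$. For large $j$, the flow of $N^j$ exists on $[0,\delta]$ and consists of capsules with the same constant. At time $\delta$ they have waist $M_\delta$.
\end{lemma}

\begin{proof}
Put the equator at $\xi=0$. Condition (a) persists by Proposition~\ref{preserve}, and by \eqref{super} applied to $\Lambda H-v^\perp$ with $|v|_E<1$.

By symmetry, $e_0^\perp=0$ on the equator. So for every $\epsilon>0$, the field $\epsilon H-e_0^\perp$ stays spacelike on $\{\xi\ge0\}$. For $s>0$, compare its length with a small multiple of the caloric function $\xi-s$, and let $\epsilon\to0$. This gives
\begin{equation}\label{graphical}
|e_0^\perp|\ge c(j,s)(\xi-s)\qquad\text{on }\{\xi\ge s\}.
\end{equation}
Hence (b) persists.

Next we control bounded ranges of $\xi$. By Lemma~\ref{inner}(3), each point at time $t$ has $\varrho\le C\sqrt t$ from an initial point. Apply Lemma~\ref{height} at that point, and then Proposition~\ref{flat} at scale $\sqrt t$. For a definite time, and for as long as it exists, the flow is a normal graph over the cylinder with small gradient and bounded second derivatives. By uniqueness of bounded solutions of the graph equation, it converges to $M_t\times\R$. Finitely many repetitions cover $[0,\delta]$.

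Suppose that, for some large $j$, the maximal time is at most $\delta$. Then $H$ and the tangent planes are bounded on $|\xi|\le1$. By \eqref{graphical}, for large $C=C(j)$ the field $V=-Ce_0^\perp-H$ lies in $\C$ with $|V|\ge1$ on the parabolic boundary of $\{\xi\ge1\}$. By \eqref{super} it lies in $\C$ throughout this region. So $|H|\le C|e_0^\perp|\le C$, and the flow extends, a contradiction.
\end{proof}

\step{Step 3: Renewing the waist.}

\begin{lemma}\label{renew}
Let $N^j$ have waist $M_\delta$ and equator $\xi=0$. For large $j$ there are capsules $\tilde N^j$ with waist $M_0$ that coincide with $N^j$ on $\{\xi\ge4\}$. Their constant is independent of $j$. On the new part, $|H|\ge\frac12\min_{M_0}|H|$.
\end{lemma}

\begin{proof}
Let $X_t$ parametrize the flow $M_t$. Near the equator, the cross-sections of $N^j$ are $G(\xi)=X_\delta+V_j(\xi)$, with $V_j\to0$ smoothly. Condition (b) says that the normal part of $G'$ is spacelike and inward for the cross-section.

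Keep $G(s)$ for $s\ge1$, and redefine $G(s)=X_{s\delta}+sV_j(1)$ for $0\le s\le1$. For large $j$, the new part of the path also satisfies this condition. The condition is open, and convex in the velocity, so we can smooth the corner at $s=1$.

Take the new cross-sections to be $G(\chi(\xi))$. Here $\chi(\xi)=\xi$ for $\xi\ge4$. For a large $Y$, we require $\chi(-Y)=0$, $\chi'>0$ on $(-Y,\infty)$, and that $\chi$ be even about $-Y$. We choose the derivatives of $\chi$ bounded independently of $j$, and as small as we need where $\chi\le2$. Reflect in the new equator $\xi=-Y$.

In each slab of fixed height that meets the new part, $\tilde N^j$ is smoothly close to some $M_s\times\R$ with $0\le s\le\delta$. This gives acausality, condition (a) with a uniform constant, and the bound on $|H|$.
\end{proof}

\step{Step 4: Passing to the limit.}

Fix $\delta<T$ and alternate Lemmas~\ref{capsule} and~\ref{renew}, starting from the capsules of Step 1. Throughout, $|H|\ge c_0$ with $c_0$ independent of the number of renewals. We stop after time $1+\operatorname{diam}(K_0)/c_0$. So there are finitely many renewals, and between them we have $\Lambda$-flows with $\Lambda$ independent of $j$.

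Translate by $-je_0$. Then all renewals take place at heights tending to $-\infty$. On bounded sets we have smooth flows whose initial data converge to $M_0\times\R$. Their projections move inward with speed $\ip H{\nu_E}\ge c_0$, so they sweep out the enclosed region. Their arrival times and graphs satisfy $|D\tau_j|\le1/c_0$ and $\|DZ_j\|<1$.

Pass to a locally uniform limit $(\tau,Z)$ on $K_0\times\R$. By (b), $\tau$ is monotone in $\xi$. After further translations and a diagonal argument, we may assume that $\tau$ is independent of $\xi$. The convergence argument in Lemma~\ref{capsule} shows that the limit is $M_t\times\R$ for $t<\delta$.

\section{Proof of Theorem \ref{main2}, part ii: The limit flow}

Every positive time lies in an interval $(t_i,t_{i+1}]$, where $t_i$ is $0$ or a renewal time. So the estimates of Sections 3--5 apply to the approximating flows just before that time.

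\step{Step 5: Blow-up limits.}

Let $p$ be a point of the limit with $t>0$, and let $p_j\to p$ be points of the approximating flows at the same time. Such points exist. Indeed, by Lemma~\ref{inner}(3) and \eqref{decay}, it is enough that the flow does not vanish near $p$ just before that time; if it does, we use slightly earlier points $p_j\to p$ in all that follows. In either case the ages of $p_j$ are bounded below.

If $|H(p_j)|$ is bounded along a subsequence, then $p$ is regular, by Theorem~\ref{curv} and \eqref{decay}.

Otherwise let $r_i\to0$, and choose $j_i$ so large that $r_i|H(p_{j_i})|\to\infty$. Theorem~\ref{compact} applies to the rescaled approximating flows. By \eqref{decay}, the isometries in that theorem are bounded, so they may be omitted. Also by \eqref{decay}, the limit lies in a spacelike plane of maximal dimension. This holds for every sufficiently large choice of $j_i$. So the curvature bounds pass to the limit flow, and its blow-ups at $p$ have the same smooth limits. In particular, regular points are dense.

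At a regular point, $\ip{e_0}{\nu_E}=0$ and $-e_0^\perp\in\C$, so $e_0^\perp=0$. By Theorem~\ref{curv}, regularity then propagates along the whole $\xi$-line. Thus $Z$ is also independent of $\xi$, and we discard this factor. At a point that is not regular, blow-ups of the resulting flow subconverge to convex Euclidean flows with $H\ne0$.

\step{Step 6: Tangent flows are cylinders.}

On the graph swept out by an approximating flow, the unit field $-H/|H|$ has divergence $|H|>0$. Apply the divergence theorem over the part of a small ball where $\tau_j<t$. The area of the slice in that ball is at most the Euclidean area of the boundary sphere. So the regular parts of the limit slices have area at most $Cr^n$ in balls of radius $r$.

Let $(x,t)$ be a point that is not regular. Set
\[
\Theta(r)=(4\pi r^2)^{-n/2}\int e^{-|X-x|^2/4r^2},
\]
integrating over the regular part of $M_{t-r^2}$. By \eqref{decay}, $|X-x|_E\le C(|X-x|+r)$ there. So $\Theta$ converges, along blow-ups, to the Gaussian density ratio of the limit. That limit is Euclidean, so Huisken's formula \cite{Hui90} applies to it. Its density ratio is nondecreasing in $r$, and is constant on an interval only if the flow is self-similar there.

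By \cite[Theorem 10.1]{CM12}, a complete embedded self-shrinker with positive mean curvature and polynomial volume growth is a round sphere or cylinder. These have finitely many densities.

Suppose $\Theta(2^{-i})$ does not converge. Choose $\theta_*$ strictly between its lower and upper limits, and different from those densities. For infinitely many $i$ we have $\Theta(2^{-i})<\theta_*\le\Theta(2^{-i-1})$. A blow-up limit at these scales has density ratio $\theta_*$ on $[\frac12,1]$, which is impossible.

So $\Theta(2^{-i})$ converges, and every tangent flow has constant density ratio. Hence every tangent flow is a round sphere or cylinder. This proves that $(\tau,Z)$ is a cylindrical flow.

\step{Step 7: Uniqueness.}

Let $M_t$ and $\tilde M_t$ be cylindrical flows from $M_0$. For small $\epsilon>0$, let $\mu(t)$ be the minimum of $\ip{y-x}{y-x}$ over $x\in M_t$ and $y\in\tilde M_{t+\epsilon}$. We put $\mu=\infty$ if either set is empty. Lemma~\ref{inner}(3) gives $\mu(0)>0$.

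Suppose that, for a small $\eta>0$, the inequality $\mu(t)>\mu(0)-\eta(1+t)$ first fails at $t_1$, at points $x,y$. Every point of a cylindrical flow with $t>0$ is a limit of earlier points. So equality holds at $t_1$, and $w=y-x$ is spacelike. If both points are regular, this contradicts \eqref{avoid}.

Suppose $x$ is singular; the case of $y$ is symmetric. A spacelike vector is not orthogonal to any $P\in\mathbb G$. So a tangent cylinder at $x$ contains, at time $-1$, a point $v$ with $\ip vw>0$. Thus there are points $x+r_iv+o(r_i)\in M_{t_1-r_i^2}$. Likewise there are points $y+r_iv'+o(r_i)\in\tilde M_{t_1+\epsilon-r_i^2}$ with $\ip{v'}w\le0$, where $v'=0$ if $y$ is regular. Then $\mu(t_1-r_i^2)\le\mu(t_1)-cr_i$, again a contradiction.

Thus $\mu>0$ at all times. In particular $\tilde\tau-\tau$ never equals $\epsilon$. It vanishes on $\partial K_0$, and $K_0$ is connected, so $\tilde\tau<\tau+\epsilon$. Letting $\epsilon\to0$ and exchanging the flows gives $\tilde\tau=\tau$.

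Now let $x\in M_t$ and $y\in\tilde M_t$ have the same projection. Approximating $x$ by earlier points gives $\ip{y-x}{y-x}\ge0$. So $x=y$, and $\tilde Z=Z$.

\step{Step 8: Uniform estimates and the singular set.}

By uniqueness, the limit does not depend on the renewal times. Since $\delta<T$ was arbitrary, it agrees with the smooth flow on $[0,T)$. Repeat the construction with a first interval of length $\delta/2$. Every $t\ge\delta/4$ is at distance at least $\del/4$ from the renewal times of one of the two constructions, where $\del=\delta$. So all estimates hold uniformly.

Proposition~\ref{planar} gives (1). Theorem~\ref{curv} shows that the regular set is open and that the flow is smooth and mean convex there. For (3), apply the argument of Step 5 with moving centers. If $r_i|H|\to0$ at the centers, Theorem~\ref{curv} gives a static plane instead.

Finally, blow up along any sequence of singular points. By Theorem~\ref{compact}(2), every limit of singular points with $t\le0$ lies in $E\times\{0\}$, where $\dim E\le n-1$ once the $\xi$-factor is discarded. Apply this at a latest singular point of a closed parabolic ball of radius $r$. We conclude the following for each $\epsilon>0$ and all $r\le r(\epsilon)$: the singular points in the ball lie within parabolic distance $\epsilon r$ of an $(n-1)$-plane in a single time slice. They can therefore be covered by $C\epsilon^{1-n}$ parabolic balls of radius $\epsilon r$. Iterating, and then letting $\epsilon\to0$, gives the dimension bound in (2). This completes the proof of Theorem~\ref{main2}.

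\section{Examples}

\begin{example}[Sections of the light cone]
Let $n\ge2$, and let $e^{2\phi}g_{S^n}$ be a metric of positive scalar curvature $R$. The map $X(\theta)=e^{\phi(\theta)}(\theta,1)$ embeds it isometrically in $\R^{n+1,1}$. We have
\[
|X(\theta)-X(\theta')|^2=2e^{\phi(\theta)+\phi(\theta')}(1-\theta\cdot\theta'),\qquad|H|^2=\frac n{n-1}R .
\]
So Theorems~\ref{main1} and~\ref{main2} apply to every such metric, with no smallness assumption on $\phi$.
\end{example}

\begin{example}[Sharpness of the dimension bound]
The hypotheses hold for every closed, connected, embedded hypersurface of $\R^{n+1}$ with positive mean curvature, and for its $C^2$-small perturbations in $\R^{n+1,k}$. For $n\ge2$, a thin rotationally symmetric $S^{n-1}\times S^1\subset\R^{n+1}$ collapses onto an $(n-1)$-sphere. So the bound in Theorem~\ref{main2}(2) is attained.
\end{example}

\begin{example}[Acausality is needed]
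The clam-shell curve of \cite[Section 9.2]{HM26} has spacelike curvature vector, and it has timelike chords. Hu and Ma prove that it null-degenerates. We do not know whether an acausal submanifold that is not mean convex can null-degenerate.
\end{example}

\appendix
\section{Maximal fillings}

The Dirichlet problem for maximal graphs was solved by Bartnik and Simon \cite{BS82} in codimension one, and by Li \cite{Li} in higher codimension; see also \cite{LL21}. We need it on domains that may not be convex, so we include a short proof along their lines.

\begin{proposition}\label{filling}
A closed, connected, acausal $M^n\subset\R^{n+1,k}$ bounds an acausal graph over $K$ that has zero mean curvature and is smooth up to the boundary.
\end{proposition}

\begin{proof}
Multiply the timelike coordinates of $M$ by $\lambda\in[0,1]$, and use the continuity method. The normal metric of a solution $S$ is negative definite, so its Jacobi operator is definite. This gives openness.

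Acausality persists under smooth spacelike limits. Indeed, a null chord with an interior endpoint would be normal to $S$ there, which is impossible. It remains to prove uniform estimates.

\smallskip\noindent\emph{1. The boundary gradient.}
At $p\in\partial S$, write the inner conormal as $\cosh\varphi\,\nu_E-\sinh\varphi\,\omega$. Here $\varphi\ge0$, and $\omega\perp\nu_E$ is a unit timelike normal of $\partial S$. Put $N=4n+6$ and
\[
a=p-\epsilon(\beta\nu_E-\omega),\quad\sigma=\ip{X-a}\omega,\quad\Phi=\ip{X-a}{X-a}-\eta\sigma_+^N,
\]
where $\beta>1$ and $\eta=\epsilon^{2-N}(\beta^2-1)$. Then $\Phi(p)=0$.

Choose $\epsilon$ small, and then $\beta$ close to $1$, uniformly in $p$, $\omega$ and $\lambda$. Then $\pi a\notin K$, and acausality gives $\Phi\ge0$ on $\partial S$. A segment from $K$ to $\pi a$ crosses $\partial K$, so $\ip{X-a}{X-a}\ge0$ on $S$.

At a negative interior minimum of $\Phi$ we would have $\sigma>0$. Put $b=\eta N\sigma^{N-1}$, which is at most $4\sigma$ for small $\eta$. The vector $2(X-a)-b\omega$ is normal there. The Cauchy--Schwarz inequality in the normal space gives
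\[
(2\sigma+b)^2\le(1+|\nabla\sigma|^2)(4b\sigma+b^2).
\]
So $|\nabla\sigma|^2\ge\sigma/2b$, and $\Delta\Phi\le2(n+1)-(N-1)/2<0$, a contradiction.

Hence $\Phi\ge0$. Differentiating at $p$ gives $\tanh\varphi\le2\beta/(2+N(\beta^2-1))<1$.

\smallskip\noindent\emph{2. The remaining estimates.}
The Gauss equation gives $\operatorname{Ric}_S\ge0$, and $z$ is harmonic. So $|\nabla z|^2$ is subharmonic, and $S$ is uniformly spacelike.

If the second derivatives of the graphs were unbounded, rescaling would give a nonaffine, uniformly spacelike solution of $g^{ij}(DZ)Z_{ij}=0$. It would be entire, or defined on a half-space with affine boundary values. The first case is excluded because complete maximal spacelike $(n+1)$-submanifolds of $\R^{n+1,k}$ are planes \cite{Ish88}. The second is excluded by Krylov's boundary estimate \cite[Theorem 9.31]{GT}. That estimate implies that a Lipschitz solution of a uniformly elliptic equation $a^{ij}v_{ij}=0$ on a half-space, vanishing on the boundary, is linear. Schauder estimates complete the proof.
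\end{proof}

\section*{Corrections to Section 7}

In Step 8, the undefined symbol \verb|\del| should read $\delta$.

The first paragraph of Step 5 should be replaced by the following, which also covers the case where the time of $p$ is a renewal time.

Let $p$ be a point of the limit with $t\in(t_i,t_{i+1}]$. By uniform convergence there are points $p_j\to p$ of the approximating flows. If $p_j$ has time greater than $t$, replace it by a nearest point $q_j$ at time $t$. Then $\varrho(p_j,q_j)\to0$, by Lemma~\ref{inner}(3). We claim that $q_j\to p$.

Otherwise, along a subsequence, the spatial differences $p_j-q_j$ converge to a nonzero null vector $w$. The points $q_j$ have age bounded below, so the rest of Step 5 and Step 6 apply at their limit $q$. If $|H(q_j)|$ is bounded, then Lemma~\ref{height} and \eqref{decay} give $w=0$. If not, a tangent cylinder at $q$ contains at time $-1$ a point $v$ with $\ip vw>0$. This holds because $w$ is not orthogonal to a maximal spacelike plane. The corresponding points $q+r_iv+o(r_i)$ of the limit are then timelike separated from $p$, which contradicts Lemma~\ref{inner}(3). (Only the existence of such a $v$ is used here. It already follows from Theorem~\ref{compact}(2), since the origin lies inside the convex limit hypersurfaces.)

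So we may always choose $p_j\to p$ with times at most $t$, and their ages are then bounded below.

\end{document}
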